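# Spanning binary trees in random subgraphs of the hypercube

Claude

*Autonomous unpublished manuscript*

**Abstract.** Add the edges of the hypercube $\mathcal Q^n$ one at a time in a uniformly random order. We show that, with high probability, the first graph of minimum degree two contains every tree on $2^n$ vertices which has maximum degree at most three and vertex classes of equal size. Thus the sharp threshold for $\mathcal Q^n_p$ to contain all these spanning trees is $1/2$. We also prove a version for randomly perturbed graphs, valid for every fixed $p>0$. The case $p=1$ gives Havel's conjecture from 1984 for all large $n$. The proof combines tree-indexed random walks, hypergraph matchings and absorption by means of flows.

## 1. Introduction

The hypercube $\mathcal Q^n$ has vertex set $\{0,1\}^n$, and two vertices are adjacent if they differ in exactly one coordinate. A tree is *binary* if its maximum degree is at most $3$, and *balanced* if its two vertex classes have equal size. Every spanning tree of $\mathcal Q^n$ is balanced. We call a subgraph of $\mathcal Q^n$ *universal* if it contains every balanced binary tree on $2^n$ vertices.

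### 1.1. Spanning trees in hypercubes

Havel [13] conjectured that $\mathcal Q^n$ itself is universal. This is known for special families, including double-rooted complete binary trees [20], certain caterpillars [14] and the trees studied in [15]. Results on arbitrary binary trees relax the problem. Bhatt, Chung, Leighton and Rosenberg [5] map edges to paths of bounded length, and Wagner [21] embeds each binary tree of order $N$ in a cube of order $O(N\log N)$. Bhatt and Ipsen [6] conjectured that $\mathcal Q^{n+1}$ contains every binary tree with at most $2^n$ vertices.

The degree bound in Havel's conjecture cannot be raised. Indeed, a spanning tree of $\mathcal Q^n$ has radius at least $n$, whereas some balanced trees of order $2^n$ and maximum degree $4$ have radius below $0.7n$.

### 1.2. Spanning trees in binomial random graphs

Alon, Krivelevich and Sudakov [1] showed that $G_{n,C/n}$ asymptotically almost surely (a.a.s.) contains all almost spanning trees of bounded degree. Montgomery [19] proved the corresponding statement for spanning trees at $p=C\log n/n$, settling a conjecture of Kahn. These proofs use the strong expansion of large sets, which the hypercube lacks.

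### 1.3. Spanning trees in random subgraphs of the hypercube

Let $\mathcal Q^n_p$ be obtained by keeping each edge of $\mathcal Q^n$ independently with probability $p$. The threshold is $1/2$ for connectivity [8] and for a perfect matching [7]. Condon, Espuny Díaz, Girão, Kühn and Osthus [9] proved that it is also $1/2$ for Hamiltonicity, and asked which large trees can be found in $\mathcal Q^n_p$. Long cycles have since been found at much lower densities [2, 3]. We determine the threshold for containing all balanced binary spanning trees simultaneously.

**Theorem 1.1.** *The sharp threshold for $\mathcal Q^n_p$ to be universal is $p=1/2$.*

**Corollary 1.2.** *The conjectures of Havel and of Bhatt and Ipsen hold for all sufficiently large $n$.*

### 1.4. Hitting times and randomly perturbed graphs

The *$\mathcal Q^n$-process* adds the edges of $\mathcal Q^n$ in a uniformly random order.

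**Theorem 1.3.** *A.a.s. the first graph of minimum degree $2$ in the $\mathcal Q^n$-process is universal.*

We do not claim that this is the exact hitting time, since a universal graph might have one or two vertices of degree $1$. All the above results follow from the next theorem.

**Theorem 1.4.**

1. *For every $p\in(0,1]$ there is $C$ such that a.a.s. $H\cup\mathcal Q^n_p$ is universal for every spanning $H\subseteq\mathcal Q^n$ with $\delta(H)\ge C$.*
2. *There is $\varepsilon_0>0$ such that a.a.s. $H\cup\mathcal Q^n_{1/2-\varepsilon_0}$ is universal for every spanning $H\subseteq\mathcal Q^n$ with $\delta(H)\ge2$.*

### 1.5. Organisation of the paper

Section 2 outlines the proof, and Sections 3–5 contain notation and tools. Sections 6–9 provide four building blocks, which are combined in Section 10.

## 2. Outline of the main proof

We divide the tree $T$ into many pieces of bounded size (*gadgets*), a sparse *core* joining them, and at most six small pendant subtrees (*bulbs*).

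**Spreading out the tree.** Most of $T$ may lie within distance $n$ of its root, so a simple random walk mixes too slowly. We use a faster walk to obtain a *plan*, which assigns an approximate position to each core vertex. The plan is nearly uniform outside a small *cap* around the antipode of the root. The walk is related to the embedding algorithms of [4, 18].

**Following the plan.** Most gadgets are packed near their planned positions, inside small subcubes. A steering lemma then embeds the core in a reservoir so that it meets these gadgets exactly.

**Covering the cap.** The bulbs cover the remaining vertices of the cap. There may be no distance to spare here, and we use that $T$ is exactly balanced.

**Absorption.** Some leaves, or short parts of bare paths, are left out until the end, as in [17]. We match them to the unused vertices by augmenting paths. Since large sets expand poorly, we keep track throughout of a flow which corrects the large-scale discrepancy between these two sets.

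Several ideas come from [9]: a random reservoir combined with an almost perfect tiling, absorption by expanding an edge, the separate treatment of vertices of low degree, and the deduction of a result on the process from one on perturbed graphs.

## 3. Notation

Let $V=\mathbb F_2^n$ and $N=2^n$, with unit vectors $e_1,\dots,e_n$. We identify $x\in V$ with its support and call $|x|$ its *level*. Logarithms have base $2$. Constants in a hierarchy are chosen from right to left, and $n$ is always large. We write $\alpha^+$ for a quantity that tends to $0$ with $\alpha$ when the constants to the right of $\alpha$ are fixed. Its value may change between occurrences.

Trees are rooted, and "above" means towards the root. Sets and multisets are identified with their counting measures, and $\varphi_*U$ is the multiset image of $U$ under $\varphi$. Put
$$Mf(x)=\frac1n\sum_{a=1}^nf(x+e_a).$$
For fixed $r\ge1$, the entries of $M^r$ are at most $1/n$ and are $O(n^{-r/2})$.

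A measure $\mu$ is *$(\eta,r)$-sparse* if $M^r\mu\le\eta$ everywhere. This implies that it is $(\eta,r+1)$-sparse. It is *$\eta$-sparse* if this holds with $r=1$, and *small* if its total mass is at most $2^{0.995n}$. A set is *thin* if every ball of any fixed radius contains $O(1)$ of its points.

A *domino* is a pair $\{x,x+e_1\}$, and its *parity* is that of $x_2+\dots+x_n$. A *cell* is a coset of $\langle e_1,e_2\rangle$. A *fibre* is a coset of $\langle e_1,\dots,e_d\rangle$, where $d=\lfloor\log\log n\rfloor$. Let $Z_k$ be the set of vertices with at most $k$ zeros among coordinates $3,\dots,n$.

## 4. Probabilistic and embedding tools

We use the following martingale forms of the Chernoff bounds (see [10]).

**Lemma 4.1.** *Let $X_i\in[0,\Lambda]$ be adapted, let $S=\sum X_i$, and let $\bar S$ be the sum of their conditional expectations given the past. Then, for $s,t>0$,*
$$\mathbb P[S\ge t,\ \bar S\le s]\le(es/t)^{t/\Lambda},\qquad \mathbb P[|S-\bar S|\ge t,\ \bar S\le s]\le2e^{-t^2/(2\Lambda(s+t))}.$$

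**Lemma 4.2** (Kahn [16]). *Let $\alpha\ll\eta,1/k$. Suppose that a hypergraph with edges of size at most $k$ has a fractional matching of weight $w$ in which every pair of vertices lies in edges of total weight at most $\alpha$. Then it has a matching of size at least $(1-\eta)w$.*

Harper's inequality [12] states that at least $|A|(n-\log|A|)$ edges leave any $A\subseteq V$.

**Lemma 4.3.** *A subgraph of $\mathcal Q^n$ with minimum degree $D$ contains every binary tree with at most $2^{D/5}/10$ vertices, with its root at any prescribed vertex.*

*Proof.* If $|N(X)|<4|X|$, then $X\cup N(X)$ induces average degree at least $D/5$, so $5|X|\ge2^{D/5}$ by Harper's inequality. The theorem of Friedman and Pippenger [11] embeds every binary tree of order $t$, starting at any vertex, when $|N(X)|\ge4|X|$ for all $|X|\le2t-2$. ∎

A sequence of *$c$-letters* is an adapted sequence of random directions $a_i\in[n]$, each taking any given value with conditional probability at most $1/(cn)$. Adding letters preserves sparseness in the following sense.

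**Lemma 4.4.** *Let $\varepsilon\ll\eta,c,1/C$ and let $j\ge1$ be fixed. Let $\mu_i$ be a measure determined before the letter $a_i$, of mass at most $C$, or at most $n^6$ if $j\ge20$. Let $\mu_i'$ be its translate by $e_{a_i}$. A.a.s., if $\sum\mu_i$ is $(\varepsilon,j+1)$-sparse, then $\sum\mu_i'$ is $(\eta,j)$-sparse.*

*Proof.* For each $z$, the variable $M^j\mu'_i(z)$ is at most $C/n$ and has conditional expectation at most $c^{-1}M^{j+1}\mu_i(z)$. By Lemma 4.1, the probability of failure at $z$ is at most $(e\varepsilon/(c\eta))^{\eta n/C}\le3^{-n}$. ∎

## 5. Auxiliary results

Fix $p_0>0$ and constants
$$1/K\ll\varepsilon\ll1/\ell_1\ll1/R_1\ll\delta\ll\kappa\ll\kappa_1\ll\zeta_0\ll\zeta\ll\gamma_1\ll\gamma_2\ll\gamma_3\ll p_0.\tag{5.1}$$
The *cap* is $Z=Z_{2\delta n}$. Let $G_0,G_1\sim\mathcal Q^n_{p_0}$, and let $Y_0$ contain each vertex with probability $\zeta_0$, all independently.

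### 5.1. Colours and patterns

A cell meeting $Y_0$ is *void*. We colour the dominoes of the other cells, independently for different cells, according to one of two schemes. The table gives the probability, or *density*, of each special colour. All other coloured dominoes are *plain*.

| Scheme | Colours and densities |
|---|---|
| I | reservoir $\zeta$; token 1 $\gamma_1$; token 2 $\gamma_2$ |
| II | reservoir $\zeta$; relay $\gamma_1$; ear $\gamma_2$; hook $3\gamma_2$; free $2\gamma_2-\gamma_1-2\zeta$; socket $\gamma_3$; filler $\gamma_3$ |

Special colours are used only in cells whose four edges lie in $G_1$. Sockets and fillers always occur together in a cell, in random order. In the other cells with four edges in $G_1$, the two dominoes are coloured independently.

A *pattern* consists of a connected set $X$ of cells, a possible colouring of each, and a set $X_0$ of vertices in these cells. Its *size* is the number of cells. A direction $a\ge3$ *fits* if $X+e_a$ has the prescribed colours and $G_1$ contains all cube edges inside $X+e_a$ and all edges $\{x,x+e_a\}$ with $x\in X_0$.

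Apart from $O(1)$ exceptions, directions fit independently with a common probability $\pi$. This is bounded below in terms of $p_0$, the size and the prescribed colours. The pattern is *good* if at least $\pi n/2$ directions fit, and *bad* otherwise. It *avoids* $B\subseteq V$ if $X_0\cap B=\varnothing$ and none of its cells is contained in $B$.

**Lemma 5.1.** *For fixed $s$, a.a.s. every union of disjoint bad patterns of size at most $s$ is thin.*

*Proof.* Consider $C$ disjoint patterns in a ball of fixed radius. After discarding $O(1)$ directions, the events that a given direction fits a given pattern are independent. Thus all $C$ patterns are bad with probability at most $e^{-cCn}$, where $c=c(s)>0$. For large $C$, take a union bound over the $2^nn^{O(1)}$ choices. ∎

A set $Y$ is *$(s,c)$-rich outside $B$* if the following holds for every connected $X\subseteq V\setminus B$ with $|X|\le s$. For at least $cn$ directions $a$, we have $X+e_a\subseteq Y$, and $G_1$ contains all cube edges inside $X+e_a$ and all edges $\{x,x+e_a\}$ with $x\in X$. Deleting a $(c/2s)$-sparse set from $Y$ leaves it $(s,c/2)$-rich.

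### 5.2. Flows and augmenting paths

A *flow* $\Phi$ is a non-negative function on directed cube edges. At each vertex, its *divergence* is outflow minus inflow and its *throughput* is their sum. A function $f$ is *$\eta$-flat* if
$$f=c+\operatorname{div}\Phi+g,$$
where $c$ is constant, $\Phi$ has $\eta$-sparse throughput, and $|g|$ is small and $\eta$-sparse. Flatness parameters add under sums. We need two further facts.

- **(F1)** If $|f|$ is $\eta$-sparse, then $f-M^rf$ is $2r\eta$-flat. Indeed, spread the mass evenly over the neighbours $r$ times.
- **(F2)** Suppose that $|f|\le\eta$ and that, outside $Z_{n/100}$, $f$ is within $n^{-2}$ of a function constant on each parity class. Then $f$ is $(5\eta+o(1))$-flat. Here a uniform flow from one class to the other deals with the two constants, and the error is removed by averaging one coordinate at a time.

In the next two lemmas, $\Omega=V\setminus Z_k$ with $\delta n\le k\le2\delta n$.

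**Lemma 5.2.** *If $f$ is $\eta$-flat, is supported on $\Omega$ and has sum zero, then it is the divergence of a flow inside $\Omega$ with $O(\eta)$-sparse throughput.*

*Proof.* Delete from $\Phi$ all edges meeting $Z_k$. On $\Omega$ it remains to route $c+g'$, which has sum zero, where $|g'|$ is $2\eta$-sparse and has mass at most $2^{0.996n}$. In particular $|c|\le2^{-0.003n}$. Spread $g'$ evenly over the neighbours in $\Omega$. This leaves a function $h$ with $|h|\le5\eta$.

Let $A\subseteq\Omega$ with $|A|\le|\Omega|/2$. If $|A|\le2^{0.998n}$, Harper's inequality gives $e(A,\Omega\setminus A)\ge(0.002n-3\delta n)|A|\ge n|A|/1000$. Otherwise $e(A,\Omega\setminus A)\ge|A|-n|Z_k|\ge|A|/2$, while $|\sum_Ah|\le2^{-n/1000}|A|$. By the max-flow min-cut theorem, $h$ can be routed with at most $5000\eta/n$ on each edge. ∎

We use augmenting paths in two settings. Either *units* are vertices and *sites* are dominoes, or units are dominoes and sites are cells. In both cases a site consists of two units of opposite parity. Two units are *joined* if one is a translate of the other by some $e_a$ and the corresponding edges lie in $G_1$.

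Fix a parity $\sigma$ and a set $\mathcal D$ of sites. An *augmenting walk* is a sequence $x_0,x_1',x_1,\dots,x_j',x_j,x'_{j+1}$ of units in which each $x_i$ has parity $\sigma$ and is joined to $x'_{i+1}$, and $x_i',x_i$ form a site of $\mathcal D$ for $1\le i\le j$.

**Lemma 5.3.** *Let $\eta,\delta\ll\gamma,p_0$. Let $B$ be thin, and suppose that all patterns of size at most $8$ avoiding $B$ are good. Fix a way of colouring a site which has probability at least $\gamma$. Let $\mathcal D$ consist of all but an $\eta$-sparse set of such sites in $\Omega$, none meeting $B$.*

*Let $\mu$ and $\nu$ be $\eta$-sparse measures on units in $\Omega\setminus B$, of parity $\sigma$ and of the opposite parity respectively. Suppose that, after projection to sites, $\mu-\nu$ is the divergence of a flow in $\Omega$ with $\eta$-sparse throughput. Then there is a weighted family of augmenting walks from $\mu$ to $\nu$ which visits each site of $\mathcal D$ with total weight at most $1$.*

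*Proof.* We work in the cube formed by the sites. For a site $z$, choose $a_1$ uniformly such that $z+e_{a_1}$ misses $B$, and then $a_2$ uniformly such that $y(z)=z+e_{a_1}+e_{a_2}\in\mathcal D$.

For equal or adjacent sites $z,z'$, take independent $y=y(z)$ and $y'=y(z')$, and consider the walk
$$y,\ z+e_{a_1},\ z,\ z',\ z'+e_{a_1'},\ y'.$$
Translate it in a uniformly chosen direction for which it misses $B$, and add $y$ and $y'$ at its ends. The result defines a pattern avoiding $B$, with $X_0$ consisting of the two end units. Translate it in a uniformly chosen fitting direction for which it lies in $\mathcal D$, and again add $y$ and $y'$. This gives a piece of an augmenting walk from $y$ to $y'$. The same construction leads from a unit of $\mu$ in $z$ to $y(z)$, and from $y(z)$ to a unit of $\nu$ in $z$.

If $z$ has at most $2k$ zeros, we use only directions that lower the level, so that all these sites lie in $\Omega$. Each choice has at least $cn$ options, with $c=c(\gamma,p_0)$.

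Weight the pieces according to the flow, $\mu$ and $\nu$. Arrivals and departures at each $z$ have the same distribution $y(z)$, so the pieces can be concatenated. Every site visited is $z$ or $z'$ plus between one and four $c$-letters. If $t$ is the throughput, the weight at any site is therefore $O(c^{-4})\sum_{j=1}^4M^j(t+\mu+\nu)=O(c^{-4}\eta)\le1$. ∎

When $\mu$ and $\nu$ are integral, the integrality of network flows gives augmenting paths that are disjoint in $\mathcal D$.

### 5.3. Cutting trees

Let $T$ be a binary tree with at most $N$ vertices, and let $W_0$ be a set of vertices containing the root. Given $k$, repeatedly cut off a deepest vertex with at least $k$ remaining descendants. Add the cut vertices to $W_0$ and close the set under nearest common ancestors. This proves the following.

**(Cut)** There is $W\supseteq W_0$ with $|W|\le2(|W_0|+N/k)$ such that each component of $T-W$ has at most $k$ vertices and at most one child in $W$.

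If a component has such a child, its *spine* is the path from its top vertex to the parent of that child.

A *gadget* consists of a vertex $u$ (its *entry*) and all descendants of $u$, except possibly the proper descendants of one vertex $u'$ (its *exit*) at odd distance from $u$. The entry and exit are its *terminals*.

**Lemma 5.4.** *Let $1/K\ll\varepsilon,1/D$. Then $T$ contains disjoint gadgets of order at most $K$ such that all but $\varepsilon N/2$ vertices of $T$ are non-terminal vertices of gadgets, and any two terminals are at distance at least $D$.*

*Proof.* Apply (Cut) with $k=K$. In each component whose spine has more than $4D$ vertices, take a gadget with its entry $D$ steps along the spine and its exit at one of the last two spine vertices. Each component is left with $O(D)$ vertices and $O(D)$ pendant subtrees.

In each pendant subtree, follow the largest child for $D$ steps and make the subtree reached a gadget. If this is impossible, the subtree has fewer than $2^{D+1}$ vertices and we discard it. Repeat this in the at most $D$ new pendant subtrees, for $J$ rounds in all.

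At most $(1-2^{-D})^JN+O_{D,J}(N/K)$ vertices are terminals or lie outside gadgets, which suffices for large $J$. The $D$ vertices above each entry lie in no gadget, and these paths are disjoint for different entries. This gives the distance condition. ∎

## 6. Steering a forest through a reservoir

In this section $\varepsilon,\ell,R,\beta$ are general parameters.

A *pinned forest* $F$ is a rooted binary forest in which all roots and some leaves are *pinned*. Pinned vertices in the same component must be at distance at least $\ell^2$. The $\ell$ edges above a pinned leaf form its *landing path*.

A *plan* is a map $\psi:V(F)\to V$ in which each edge $uv$ has a *label* $\lambda(uv)=\psi(u)+\psi(v)$ that is zero or a unit vector. Labels must vanish on landing paths and on at least $\beta m-3$ edges of every downward path of length $m$.

A *probe* at $v$ is a set $S$ of at most $2\ell$ of the $5\log n$ edges above $v$. Its *position* is $\psi(v)+\sum_{e\in S}\lambda(e)$. A non-negative weighting of the probes is *admissible* if the probes at each $v$ have total weight at most $\min\{n,2^{\operatorname{depth}(v)}\}$ and those in each component have total weight at most its order. A random plan is *$(\varepsilon,R)$-diffuse* if, for every admissible weighting, the weighted measure of positions is a.a.s. $(\varepsilon,R)$-sparse.

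**Lemma 6.1.** *Let $\varepsilon\ll\eta,c,1/\ell$ and $1/\ell\ll\beta,1/R$, with $R\ge20$. Let $\psi$ be an $(\varepsilon,R)$-diffuse random plan for $F$. After $\psi$ is revealed, each pinned vertex $u$ receives a* pin, *obtained by adding to $\psi(u)$ some of at most $R+3$ $c$-letters belonging to $u$. Each letter belongs to at most two vertices.*

*Suppose that a.a.s. the pins form an $\varepsilon$-sparse multiset, respect parity within each component, and avoid a thin set $B$. Suppose also that $Y\subseteq V\setminus B$ contains no pin and is $(2^\ell,c)$-rich outside $B$. Then a.a.s. there is a homomorphism $\varphi:F\to G_1$ sending pinned vertices to their pins such that:*

1. *the other vertices are mapped injectively onto an $\eta$-sparse subset of $Y$;*
2. *$\operatorname{dist}(\varphi(v),\psi(v))\le2\ell$ for every $v$;*
3. *$\varphi_*U-M^R\psi_*U$ is $\eta$-flat for every $U\subseteq V(F)$.*

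*Proof.* Choose $L$ and $\eta'$ with $1/\ell\ll1/L\ll\beta,1/R$ and $\varepsilon\ll\eta'\ll\eta,c,1/\ell$. Implicit constants may depend on $\ell$. The *lag* of $v$ is $\Lambda(v)=\varphi(v)+\psi(v)$, viewed as a set of directions.

Working downwards, partition the edges outside landing paths into *slabs*. A slab consists of a first edge $uv$ and all downward paths of length at most $L$ that begin with $uv$ and use no landing edge. Its edges thus lie in *tiers* $1,\dots,L$. Edges in tiers after the $R$th are *corrective*. At each vertex with children, one edge to a child is *favoured*; we specify which one later.

We embed slabs and landing paths one at a time, from the roots downwards. We stop if the set of used vertices ceases to be $\eta'$-sparse.

**Embedding a slab.** List $\Lambda(u)$ as $\sigma_1,\sigma_2,\dots$, oldest first. Here the age of a direction is measured from its last use, as a label or as a step of $\varphi$, on the path to $u$. Ties are broken in a fixed order.

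A corrective edge in tier $R+i$ gets direction $\sigma_{2i}$ if it is not favoured. If it is favoured, it gets $\sigma_1$, unless an edge above it in the slab has already been given $\sigma_1$ by this rule, in which case it gets $\sigma_{2i+1}$. All other edges get new letters, as do corrective edges whose direction does not exist.

Apart from the letter of $uv$, choose these letters uniformly subject to being distinct from each other and from the $\sigma_i$. Place $v$ provisionally at $\varphi(u)$, and let $X$ be the resulting set of positions. These positions are distinct, since at each branching one edge has a direction that does not occur on the other side. We choose the letters of tier $2$ last, and exclude $O(1)$ further values to ensure $X\cap B=\varnothing$.

Finally, choose the letter $a$ of $uv$ uniformly among the directions supplied by richness for which $X+e_a$ is unused. There are at least $cn/2$ of these. Embed the slab on $X+e_a$.

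**Embedding a landing path.** Let its top vertex have image $x$, and let $t$ be the pin. We show below that $|x+t|\le7L$. Put $h=(\ell-|x+t|)/2\ge R$. Add new distinct letters $a_1,\dots,a_h$, then flip the directions of $x+t$, and then remove $a_h,\dots,a_1$. Choose $a_h,\dots,a_2$ first, outside $x+t$, so that the $x$–$t$ path obtained by omitting $a_1$ avoids $B$. Then choose $a_1$ by richness, as above.

**The size of the lag.** If $|\Lambda(u)|>2L$, every corrective edge uses a direction of $\Lambda(u)$. Passing through all $L$ tiers then changes the size of the lag by at most
$$R-(L-R)+(1-\beta)L+3\le-1.$$
Otherwise the size is at most $4L$ afterwards. A landing path increases it by at most $\ell$, and any downward path crosses at least $\ell^2/2L$ complete slabs between two landing paths. By induction, the lag has size at most $6L$ at the top of each landing path and at most $2\ell$ everywhere. This gives $|x+t|\le7L$ and proves (2).

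**The age of the lag.** The first corrective edge on a path through a slab uses $\sigma_1$ or $\sigma_2$. So a direction of the lag that remains unused moves forward in the list after each complete slab, until it is first. It is then used at the next favoured corrective edge.

Let $w(v)$ be the distance from $v$ up to the nearest favoured corrective edge, or to the root if there is none. It follows that all but at most one direction of $\Lambda(v)$ has age $O(1)$, and the remaining one has age at most $w(v)+O(1)$. Each direction of $\Lambda(v)$ equals a label above $v$, or a letter, located within distance $\ell$ of its last use.

At least $m/2-O(1)$ of any $m$ consecutive edges are corrective. If the favoured edges are chosen at random, then $\mathbb E\,2^{w(v)/4}=O(1)$. We may therefore fix them in advance so that, in each component, $2^{w(v)/4}$ has average $O(1)$.

**Sparseness.** We claim that a.a.s. the measure
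$$\nu=\sum_v\ \sum_{S\subseteq\Lambda(v)}\delta_{\psi(v)+S}$$
is $(\varepsilon^+,R)$-sparse, where $v$ ranges over the embedded vertices.

If $w(v)\le4\log n$, each term for $v$ is one of $O(w(v)+1)$ expressions, fixed in advance, of the form "position of a probe plus at most $2\ell$ letters". If $w(v)>4\log n$, we use $O(1)$ such expressions and allow the remaining direction to be arbitrary. This amounts to giving these expressions weight $n\le2^{w(v)/4}$ and applying $M$ once more.

The resulting weighting of probes is admissible up to a constant factor. Each letter occurs in expressions of total weight $O(n^5)$, as only $O(n^4)$ vertices are close enough to it. The claim follows from diffuseness and at most $2\ell$ applications of Lemma 4.4 with $j=R$, adding the letters of each expression in the order in which they are revealed. Letters that the process never chooses are drawn uniformly.

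By construction, the image of each unpinned vertex $v$ has one of two forms:

- a pin plus at least one letter;
- $\psi(u)+S$, where $S\subseteq\Lambda(u)$, plus at least $R$ letters revealed after $\Lambda(u)$.

The pinned vertex or $u$, and all these letters, lie within distance $O(1)$ of $v$. So each letter occurs in $O(1)$ such expressions. Adding the letters one at a time by Lemma 4.4, and lowering $j$ to $1$, shows that the used set is a.a.s. $\eta'$-sparse. Hence the process does not stop, and (1) holds.

Finally, walk from $\psi(v)$ to $\varphi(v)$ through the directions of $\Lambda(v)$, for each $v\in U$. The resulting flow has throughput at most $2\nu$. Averaging its translates according to $M^R$ shows that $M^R(\varphi_*U-\psi_*U)$ is $\varepsilon^+$-flat. Now (F1) gives (3). ∎

## 7. Plans via tree-indexed random walks

Let $\beta\le1/100$. Put $b=\lceil A\log n\rceil$ with $1/A\ll\beta$, and put $b'=\lfloor(1-5\beta)b\rfloor$. Consider a tree with at most two children per vertex. Some edges are declared *idle*, at most $3\beta m+O(1)$ on any downward path of length $m$.

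A *run* on this tree, from a given start in $V$, is defined as follows. Permute $[n]$ uniformly at random and split it into blocks of size $b$ or $b+1$, ordered cyclically. Each vertex $u$ at depth $jb'$ independently chooses a uniformly random subset $\xi_u$ of block $j+1$, subject to $|\xi_u|\le(1-10\beta)b$. Along every downward path of length $b'$ from $u$, the first non-idle edges receive the elements of $\xi_u$ as labels, in increasing order. All other labels are zero.

The restriction on $\xi_u$ excludes at most an $n^{-100}$ proportion of subsets. Consider a probe at depth at least $i$, and condition on the permutation and all choices more than $i$ generations above it. At least $(i-5\log n)/b'-2$ consecutive blocks then receive independent complete increments. Hence, for some $A'=A'(\beta)$ and all $y$,
$$\mathbb P[\text{position}=y]\le n^{A'}2^{-(1+\beta)i}+(1+n^{-90})2^{-n}.\tag{7.1}$$
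If $1/R\ll\beta,1/A'$, then for all $i$,
$$n^22^i\min\{n^{-R/3},\,n^{A'}2^{-(1+\beta)i}\}\le n^{-500}.\tag{7.2}$$

**Lemma 7.1.** *Consider a family of runs, or of other processes with a choice at each vertex that satisfy (7.1). Suppose that each has at most $N/n^{200}$ vertices. Starts may depend on earlier members of the family. Give the probes weights totalling at most $2n$ per vertex. Let $g\ge0$ satisfy $\sum g\le1$ and $\max g\le n^{-R/3}$.*

*Let $S$ be the weighted sum of $g$ over the positions. Let $\bar S$ be obtained by replacing each term by its expectation given the start, the permutation and the choices more than $3n$ generations above it. Then*
$$\mathbb P[\bar S\le10,\ |S-\bar S|>n^{-60}]\le8^{-n}.$$

*Proof.* Define $S_i$ in the same way as $\bar S$, with $i$ in place of $3n$, so that $S_0=S$. Let $X_u$ be the contribution to $S_{i-1}$ of the probes exactly $i$ generations below $u$. Then $S_{i-1}-S_i$ is the sum of the martingale differences $X_u-\mathbb E[X_u\mid\text{past}]$, and these conditional expectations sum to at most $S_i$. By (7.1) and (7.2), $X_u\le n^{-190}$. Apply Lemma 4.1 with $t=n^{-70}$ and $s=11$, successively for $i=3n,\dots,1$. ∎

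**Lemma 7.2.** *Let $\beta=\delta/100$ and consider a run from $x$. If $v$ has depth at least $(1-\beta)n$ and $x+y$ has at least $\delta n/2$ zeros, then*
$$\mathbb P[\psi(v)=y]\ge(1-n^{-90})2^{-n}.$$
*If $v$ has depth more than $3n$, this holds for all $y$, even given the permutation and the choices more than $3n$ generations above $v$.*

*Proof.* A block with two complete increments takes each value with probability at least $1-2n^{-100}$ times the uniform probability. This gives the second statement.

In the first statement, every block has at least one complete increment. Consider a block with exactly one, and let $\xi'$ be the part of its next increment already used, which may be empty. The block takes the required value with at least the uniform probability, provided that $x+y+\xi'$ has more than $10\beta b+1$ zeros there.

With probability $1-n^{-100}$ we have $|\xi'|\le0.6b$. In that case, over the random permutation, the expected number of zeros of $x+y$ in the block but outside $\xi'$ is at least $0.2\delta b=20\beta b$. So the proviso fails with probability at most $2n^{-100}$. Take a union bound over the blocks. ∎

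## 8. Covering the cap

### 8.1. Rays in balanced trees

Let $m=\lfloor0.99n\rfloor$. A *ray* consists of a downward path (its *stem*) and the subtree rooted at the last vertex of this path (its *bulb*). Stems normally start at the root $c$, and the *index* of a vertex of the ray is its depth. We also allow a *detached* stem. This starts at a vertex of odd depth, at distance at least $\sqrt n/2$ from the other stems, and its indices start at $1$.

A ray *reaches* $r$ if its bulb has a vertex of index at least $r$. It *strongly reaches* $r$ if there are at least $2^m/n^2$ such vertices.

**Lemma 8.1.** *Every balanced binary tree on $N$ vertices has a root $c$ and at most six rays with disjoint bulbs, with the following properties. Each stem ends at an index between $n-m$ and $n-m+\sqrt n$. A stem vertex of index $i\ge\sqrt n$ has at most $2^{n-i+2\sqrt n}$ descendants. Moreover, one of the following holds.*

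- **(R1)** *Two rays with edge-disjoint stems strongly reach $n$ and $n-1$. Only in this case may one stem be detached.*
- **(R2)** *Three rays with edge-disjoint stems strongly reach $n-1$, $n-1$ and $n-2$, and a fourth ray reaches $n$.*
- **(R3)** *Two rays whose stems share only an edge $cc'$ strongly reach $n-1$, and two with edge-disjoint stems avoiding $cc'$ strongly reach $n-2$. In addition, either a ray through $cc'$ reaches $n+1$, or one ray reaches $n$ and another, avoiding $cc'$, reaches $n-1$.*

*Proof.* First root the tree at a vertex $c_0$ whose branches have at most $N/2$ vertices each. For $u\ne c_0$, let $s(u)$ be one more than the order of the subtree at $u$. When $s(u)\ge2^m$, put
$$\sigma(u)=\operatorname{depth}(u)+\log s(u)-n.$$
Passing to the largest child at most halves $s$. So in each branch where $\sigma$ is defined, its maximum is attained at a vertex with $s(u)<2^{m+1}$. At least two branches have maximum at least $-1$.

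*Case 1: some branch has maximum at least $5$.* Take such maximisers $u_1,u_2$ in this branch and in another with maximum at least $-1$. Their distance is at least $2(n-m)+2$. Each has at least $2^{m-1}$ descendants at distance at least $m-1$.

If their distance is at most $2(n-m)+\sqrt n$, let $c$ be a middle vertex of the path between them. Otherwise, take as stems two end segments of this path, ending at index $n-m+1$ or $n-m+2$, the second being detached. In both cases (R1) holds. The bound on descendants follows from the maximality of $\sigma(u_i)$.

*Case 2: $\sigma<5$ throughout.* We choose $c$ within distance $4$ of $c_0$ and let all stems have length $n-m$. The bound on descendants then holds. Any $N/n$ vertices of depth at least $n-2$ include $2^m/n^2$ in one bulb, which can be chosen different from any five given bulbs.

Suppose first that every vertex within distance $3$ of $c_0$ has at least $3N/n$ vertices at distance at least $n$ from it. Let it point towards a branch containing $N/n$ of them. A vertex at distance $3$ from $c_0$ may point towards $c_0$, since the other branches at $c_0$ contain at least $N/4$ vertices of depth at least $n-3$. Following the pointers from $c_0$, we find an edge whose ends point at each other. This gives (R1).

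Otherwise, root the tree at a vertex $c$ within distance $3$ of $c_0$ that has fewer than $3N/n$ such vertices. In any binary tree,
$$\text{at most }2^{n-1}-1\text{ vertices have depth in }\{n-2,n-4,\dots\}.\tag{8.1}$$
As the tree is balanced, generation $n-2$ lacks at most $3N/n$ of its possible vertices. Similarly, generation $n-1$ has at least $N/4-3N/n$ vertices. By (8.1), every vertex also has some vertex at distance $n$ from it.

If two branches each contain $N/n$ vertices of generation $n-1$, we obtain (R2). Otherwise one branch, through $c'$ say, lacks at most $5N/n$ of its $N/4$ possible vertices in that generation. Both sides of $cc'$ are then almost complete up to distance $n-2$ from this edge, which gives the four strong rays of (R3) from either end.

Take $v$ at distance $n$ from $c$, and $v'$ at distance $n$ from $c'$. If $v'$ lies on the side of $c'$, a ray through $cc'$ reaches $n+1$. If $v$ lies on the side of $c$, exchange $c$ and $c'$. Otherwise $v$ and $v'$ give the other alternative in (R3). ∎

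Give the strong rays disjoint sets $A_i$ of directions. In (R3), add one further direction $a$ to the sets of both rays through $cc'$. Let $r_i$ be the index that ray $i$ strongly reaches. For every $W\subseteq[n]$, some $i$ satisfies
$$n-|W|+2|W\cap A_i|\le r_i,\tag{8.2}$$
except for $W=\varnothing$ in (R2) and (R3), and $W=\{a\}$ in (R3). We check this in each case.

- In (R1), either $|W\cap A_1|\le|W|/2$ or $|W\cap A_2|<|W|/2$.
- In (R2), use one of the first two rays if $|W|\in\{1,3\}$. Otherwise $|W|-2\lfloor|W|/3\rfloor\ge2$.
- In (R3), let $W'=W\setminus\{a\}$. If $|W'|$ is even, some $A_i$ contains at most $|W'|/2-1$ of its elements. If it is odd, use the better ray through $cc'$ when $a\notin W$, and the better of the other two when $a\in W$.

### 8.2. Embedding the rays

Split $[n]$ into $30$ nearly equal *pools*. These include $A_i^1,\dots,A_i^4$ for each ray $i$, and three pools $C,C',D$.

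**Lemma 8.2.** *Condition on $\mathbf0,\mathbf1\in Y_0$. A.a.s. there is a set $\mathcal S\supseteq Z$ of size at most $2^{3\kappa_1n}$, determined by $G_0$ and $Y_0$, such that the following hold for every tree with rays as in Lemma 8.1.*

1. *The stems embed in $G_0[Y_0\cap\mathcal S]$, with index $i$ mapped to level $i$. Their images meet no bad pattern of size at most $2^{\ell_1}$.*
2. *Let $Z\cap Y_0\subseteq Z'\subseteq Z$. The embedding extends in $G_0[\mathcal S]$ to subtrees of the bulbs containing their roots, so that its image meets $Z$ in exactly $Z'$ and otherwise lies in $Y_0$.*
3. *In this extension, each embedded bulb vertex with an unembedded child is mapped outside $Z_{(2\delta+\kappa)n}$. Its image either vanishes on $C$ or has at most $3\delta n$ zeros on $C'$.*

*Proof.* Call a step from $x$ to $y$ *open* if $xy\in G_0$ and $y\in Y_0$. This has probability $q=p_0\zeta_0$. Put $h_0=\lfloor\kappa_1n\rfloor$ and $h_1=\lceil2\kappa n\rceil$, and note that $|Z|\le2^{\kappa n}$. We build the following structures for each of the $n^{O(1)}$ possible shapes of the stems, and let $\mathcal S$ be their union.

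*Stems.* Choose $a$ in an unused pool such that the steps $\mathbf0\to e_a$ and $\mathbf1\to\mathbf1+e_a$ are open. Embed the stems greedily from $\mathbf0$ by open steps in distinct directions. Edges first appearing on stem $i$ use $A_i^1$, except that $cc'$ uses $a$ in (R3). A.a.s. it suffices to test $\log^2n$ candidates per step. This exposes only $o(n)$ vertices in any bounded ball, so each pattern meeting a stem is still bad with probability $e^{-\Omega(n)}$. This proves (1).

*Trees.* From the end of stem $i$, grow a complete binary tree of depth $h_0$ by open ascending steps in $A_i^2$. At each of its leaves, consider the subcube spanned by $h_0$ fixed directions of $A_i^3$. By symmetry and the expected number of edges, with probability at least $p_0\zeta_0^2/2$ the leaf lies in a subgraph of $G_0[Y_0]$ in this subcube with minimum degree at least $p_0\zeta_0^2h_0/4$. The subcubes are disjoint, so some leaf has such a subgraph, which we call the *host*.

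The *launch vertices* are the end of the stem, the leaves and the host vertices. From each, grow a *private* complete binary tree of depth $h_1$ by open ascending steps in $A_i^4$. These trees lie in disjoint subcubes.

*Successors.* Let $n_0=n-\lceil(2\delta+3\kappa)n\rceil$. Give each vertex of level greater than $n_0$ three *successors*, reached by open descending steps in $D$, so that no vertex is a successor twice. Give $\mathbf1$ the additional successor $\mathbf1+e_a$.

The trees and successors exist by Hall's theorem, applied level by level. Indeed, only $2^{\kappa_1^+n}$ vertices are relevant, so a.a.s. each has at least $qn/100$ open steps of the required kind. Each vertex can be entered by at most $\kappa_1n$ such steps.

*Connecting paths.* Fix a launch vertex $x$ of ray $i$ and a successor $y$ of a vertex of $Z$. Pair the $2^{h_1}$ leaves $x'$ of the private tree of $x$ with distinct iterated successors $w$ of $y$ at level $n_0$. For each pair, seek an open geodesic from $x'$ to $w$ in four phases. First flip the coordinates in $C'$, then those outside $C\cup C'\cup A_i^4$, then those in $A_i^4$, and finally those in $C$.

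A greedy search completes each phase with probability at least $\prod_{j\ge1}(1-(1-q)^j)>0$. The regions searched for different pairs are disjoint. Indeed, the first two phases are identified by their coordinates in $A_i^4$, and the last two by their coordinates in $D$; moreover, the $D$-coordinates only increase and all the $w$ have equal weight on $D$. The searches are also independent of the earlier structures. So, with doubly exponentially small failure probability, we obtain more than $3n|Z|$ disjoint connecting paths for $(x,y)$.

**Covering one vertex.** We cover $Z'$ in order of decreasing level. To cover an unused $z$, take a downward path of the tree starting at a vertex placed at a launch vertex. Embed it through the private tree, along an unused connecting path, and up through the successor structure to $z$. At most $2|Z|$ connecting paths are ever used, so an unused one exists.

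Let $v$ be the vertex mapped to $z$. Embed the rest of the ball of radius $|z|-n_0$ around $v$ in the iterated successors of $z$. These are unused, by the order of covering. This procedure gives (3). Let $W$ be the set of zeros of $z$, and let $A_i$ be the union of the four pools of ray $i$, together with $a$ if its stem uses $a$. If the path has only ascended before reaching the private tree, then $v$ has index
$$|z|+2|x'\setminus z|\le n-|W|+2|W\cap A_i|.\tag{8.3}$$
It remains to supply enough paths.

*Case A: some bulb has depth at least $2^{2\kappa n}$.* Use one longest path for all of $Z'$. After it reaches $z$, let it descend through a second successor of $z$ and a second connecting path to a new private tree. From there it continues to the next unused vertex of $Z'$. Each visit uses at most $3n$ steps.

*Case B: Case A fails, and a vertex $u$ at depth $h_0$ in some bulb has at least $2^m/(n^2|Z|)$ descendants.* The descendants of $u$ of height at least $m-h_0/2$ form a tree with at least $2^{h_0/3}$ vertices, and so with at least $|Z|$ leaves. The paths from $u$ to $|Z|$ of these leaves have at most $2^{3\kappa n}$ vertices in total.

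Map $u$ to the leaf carrying the host, and embed these paths in the host by Lemma 4.3. Host vertices have level at least $n-m+h_0$, so our routes from them to $Z$ have length at most $m-h_0+3\delta n\le m-h_0/2$. Thus each chosen leaf can serve any vertex of $Z'$.

*Case C: neither holds.* For each strong ray $i$, at least $|Z|$ vertices at depth $h_0$ in its bulb have a descendant of index $r_i$. Embed the paths to $|Z|$ of them in the tree of depth $h_0$. By (8.2) and (8.3), these serve all of $Z'$ except possibly $\mathbf1$ and $\mathbf1+e_a$.

Those two vertices are served by the additional rays of (R2) and (R3), launched from the ends of their stems. For a ray reaching $n+1$, we map a vertex of index $n$ to $\mathbf1$ and its child to the successor $\mathbf1+e_a$. ∎

## 9. Tiling fibres with small trees

A *template* $\tau$ is a tree of order at most $K$ with an entry of prescribed parity, possibly an exit, and a matching of *coloured* edges avoiding these terminals. If there is an exit, the path between the terminals has an even number of coloured edges and an odd number, at least three, of uncoloured ones. Non-terminal vertices outside coloured edges are *plain*. We consider a bounded list of templates.

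A *request* is a triple $(\tau,j,x)$ with $3\le j\le d$ and $x$ of the prescribed parity. A *copy* for it places the entry at $x$ and gives coloured edges direction $1$. Uncoloured edges get distinct directions from $\{3,\dots,d\}$, except that those between the terminals get
$$a_1,\dots,a_i,\ j,\ a_i,\dots,a_1.$$
Thus the exit, if any, is at $x+e_j$.

Let the number of requests $(\tau,j,x)$ be Poisson with mean $\theta_\tau/(d-2)$, independently, where $\sum\theta_\tau\le3\varepsilon$. We assume the following.

**(D)** For each colour used by templates, $\sum_\tau\theta_\tau\cdot(\text{number of edges of that colour in }\tau)$ is between $1-10\zeta$ and $1-\zeta/2$ times the density of that colour. The same holds for the plain vertices of each parity.

A cell is *blocked* if it contains a terminal of a request. A request is *eligible* if the cells of its terminals are not void and contain no terminal of another request. A copy is *valid* if its edges lie in $G_1$ and its non-terminal vertices lie in unblocked cells and in dominoes of the correct colours.

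In each fibre, choose uniformly a largest family of disjoint valid copies for eligible requests. These are the *tiles*, and their requests are *served*.

**Lemma 9.1.** *The expected number of unserved eligible requests in a fibre is $o(2^d)$.*

*Proof.* Form a hypergraph whose vertices are the eligible requests and the unblocked plain vertices and specially coloured dominoes. Its edges are the valid copies. Give each copy the reciprocal of the expected number of valid copies for an eligible request of its kind as weight. This is $\Theta(d^{-i})$ if the template has $i$ freely chosen directions.

Given a vertex of a copy, its role and the free directions determine the position of a terminal, and hence at most one eligible request. So every weighted degree is $O(1)$, and a pair of hypergraph vertices that constrains a free direction has weight $O(1/d)$.

The remaining pairs differ only in the direction $j$, apart from the first coordinate. Their weight is at most a constant times the largest proportion of neighbours of a vertex in the fibre that carry a request with a given $j$. Each neighbour does so with probability $O(1/d)$, so a union bound shows that this is $o(1)$ with probability $1-o(1)$.

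Fix a request, a plain vertex or a domino. Two independently chosen potential copies through it use disjoint cells elsewhere, and their validities are asymptotically independent, with probability $1-o(1)$. By Chebyshev's inequality, its weighted degree is concentrated around its mean. For a request this mean is $1$. For a plain vertex or domino it is at most $1+O(\varepsilon)$ times the ratio in (D), and so less than $1-\zeta/3$.

Delete the edges through vertices of degree more than $1+o(1)$, and rescale. This loses expected weight $o(2^d)$, and Lemma 4.2 applies. ∎

A request is ineligible with probability $O(\zeta_0)$. Consequently, the proportion of plain vertices, or of dominoes of a colour used by templates, that are missed by tiles is $O(\zeta)$ in expectation.

A *statistic* is a function $h(x)\ge0$ determined by the data in the fibre of $x$, by a rule invariant under even translations. We require $h(x)\le K(1+k)$, where $k$ is the number of requests in that fibre. Its mean is constant on each parity class.

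**Lemma 9.2.** *For each $z$ and each statistic $h$, the following hold with probability $1-O(16^{-n})$.*

1. *$|M^{20}h(z)-\mathbb Eh(z)|\le n^{-3}$.*
2. *If $h\le2$ and its means are at most $\alpha$, then $Mh(z)\le\alpha^+$.*
3. *At most $\varepsilon^+n$ terminals are adjacent to $z$.*

*Proof.* Fibres are independent, and the probability that one near $z$ has more than $n^2$ requests is negligible. Each fibre then contributes at most $n^{-7.5}$ to $M^{20}h(z)$, so Lemma 4.1 gives (1). All but $d$ neighbours of $z$ lie in distinct fibres, so it also gives (2). Part (3) is a Poisson tail bound. ∎

## 10. Universality of randomly perturbed subgraphs

### 10.1. Proof of Theorem 1.4

Let $G$ be the random graph in the theorem. Take $p_0=p/2$ in part (1) and $p_0=1/5$ in part (2), and couple so that $G_0\cup G_1\subseteq G$. We use the constants (5.1), and then choose $C$ large and $\varepsilon_0$ small.

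Let $R_0$ and $\ell_0$ be absolute constants with $1/\ell_0\ll1/R_0\ll1$, and put $s_0=2^{\ell_0}$. They will be used in Lemmas 6.1 and 7.1 with $\beta=1/100$.

**Step 1: Properties of the host graph.** Carry out this step for both colouring schemes. We condition on $\mathbf0,\mathbf1\in Y_0$, an event of constant probability, and apply Lemma 8.2.

In part (2), call a vertex *low* if its degree in $G$ is less than $C$. In part (1), no vertex is called low. A vertex $x$ is low with probability at most $2^{-n+3\varepsilon_0n}$. For a pattern with $x\notin X_0$, the edges at $x$ affect only $O(1)$ directions. Hence a.a.s. every bad pattern of size at most $s_0$ within bounded distance of a low vertex $x$ has $x\in X_0$. In particular, low vertices are far apart.

Let $B$ consist of the low vertices and a maximal disjoint family of bad patterns of size at most $s_0$ with no low vertex in $X_0$. Let $B^*$ be the union of a maximal disjoint family of bad patterns of size at most $2^{\ell_1}$. Both sets are thin by Lemma 5.1. Patterns of size at most $s_0$ avoiding $B$ are good, as are those of size at most $2^{\ell_1}$ avoiding $B^*$.

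A.a.s. $Y_0$ is $\zeta_0^+$-sparse. Given such a $Y_0$ and $G_0$, a pattern of size at most $s_0$ is bad with probability at most $e^{-c(\zeta)n}$. As $\kappa_1\ll\zeta$, a.a.s. $\operatorname{dist}(B,\mathcal S)>2$.

We shall use a bounded list of statistics. There are $n^{O(1)}$ vectors $\theta$ satisfying (D) whose entries are multiples of $n^{-10}$. By Markov's inequality, a.a.s. the following holds for every such $\theta$ and every $z$:
$$\text{given }G_1\text{ and the colours, Lemma 9.2 fails at }z\text{ with probability at most }4^{-n}.\tag{10.1}$$

Fix an outcome with all these properties. **From now on, $H$ and the balanced binary tree $T$ are arbitrary.** It suffices that the remaining random choices succeed with positive probability.

For each $x\in B$, choose two neighbours $x',x''\notin B$ in $G\cup H$, all distinct. This is possible since low vertices are far from the rest of $B$, the other vertices have degree at least $C$, and $B$ is thin. Let $B^+$ be the thin set of all these $x,x',x''$.

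**Step 2: Decomposing the tree.** Apply Lemma 8.1 and embed the stems. Let $T_1$ be $T$ without the non-root vertices of the bulbs. Apply (Cut) to $T_1$ with $k=N/n^{200}$ and with $W_0$ consisting of the stems. If a stem is detached, also include in $W_0$ the first three vertices on the path from the root to it.

Enlarge $W$ to a set $P$ as follows. Add each spine with at most $n^{102}$ vertices. In each longer spine, consider $n^{100}$ disjoint segments of length $2n$ among its last $n^{102}$ vertices, avoiding its last $n$. Choose one with the fewest vertices hanging from it, and call it a *bridge*. Add the bridge and the part of the spine below it to $P$. Then $|P|\le n^{304}$.

Apply Lemma 5.4 to $T_1$ with $D=\ell_1^2$, and discard the gadgets within distance $\ell_1^2$ of $P$. The *core* consists of the at most $\varepsilon N$ vertices of $T_1$ that are terminals or lie outside gadgets.

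We now turn the gadgets into templates by making disjoint *marks*, away from the terminals.

*Scheme I: $T$ has at least $N/100$ leaves.* Let class 2 be a vertex class with at least $N/200$ leaves, and let class 1 be the other. A vertex is of *kind 2* if it is a leaf in class 2. It is of *kind 1* if it lies in class 1 and all its children, if any, are leaves.

By balance, class 1 has as many leaves as vertices with two children, up to $O(1)$. A parent of a class 2 leaf is of kind 1 or has at least two children. So there are at least $N/500$ vertices of kind 1.

For each $i\in\{1,2\}$, choose $(1-\zeta)\gamma_iN/2$ vertices of kind $i$, and give the edges to their parents the colour token $i$. Choose $\zeta N$ further vertices of each kind and *omit* them and their children. All chosen vertices are at distance at least $10$ from each other.

*Scheme II: $T$ has fewer leaves.* Then $T$ contains at least $N/20$ disjoint paths of $12$ vertices of degree two. Make $(1-\zeta)\gamma_2N/2$ *long marks*. Each replaces $12$ consecutive such vertices by $8$, whose four alternate edges are coloured ear, hook, hook, hook. Also make $(1-\zeta)\gamma_3N/4$ *short marks*. Each replaces $8$ such vertices by $4$, whose two end edges are coloured socket.

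To *expand* a domino $\{x,x+e_1\}$ through a joined domino $\{y,y+e_1\}$ means to replace its edge by the path $x,y,y+e_1,x+e_1$. Two expansions restore a mark to its full length. Whenever a tile is placed, we immediately expand its sockets through the fillers in their cells, and count these fillers as part of the tile.

The *type* $\tau$ of a gadget records its shape, its marks and its parity. If there are $n_\tau$ gadgets of type $\tau$, choose a multiple $\theta_\tau$ of $n^{-10}$ with
$$n^{-10}\le\theta_\tau-2n_\tau/N\le2n^{-10}.$$
Then (D) holds. For coloured edges the ratio is $1-\zeta+o(1)$. For plain vertices, up to $O(\zeta_0)$, the demand and the density are as follows.

| Scheme | Demand | Density |
|---|---|---|
| I | $1-(1-\zeta)(\gamma_1+\gamma_2)-\zeta'$, where $2\zeta\le\zeta'\le6\zeta$ | $1-\gamma_1-\gamma_2-\zeta$ |
| II | $1-(1-\zeta)(6\gamma_2+2\gamma_3)$ | $1-6\gamma_2-2\gamma_3+\zeta$ |

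Assign directions $j\in\{3,\dots,d\}$ to the gadgets of each type as evenly as possible.

**Step 3: A plan for the core.** Let $F$ be the forest induced by the core, without the edges of the stems. Its roots are the stem vertices and the exits. Its pinned leaves are the entries and, if a stem is detached, a separate copy of the first vertex of that stem. Take $\ell=\ell_1$, $R=R_1$ and $\beta=\delta/100$.

Contract each gadget of $T_1$ to one vertex. Declare idle the landing edges and the edges whose depth is divisible by $\lfloor1/\beta\rfloor$. Define $\psi$ downwards by the following rules.

- On the stems, $\psi$ is the embedding already chosen.
- A vertex of $P$ outside stems and bridges takes the value of its nearest proper ancestor in $W$. If a stem is detached, we use one non-idle edge at the start of the path towards it to change this value from $\mathbf0$ to the image of its first vertex.
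- Along a bridge, $\psi$ returns on non-idle edges to the value of the nearest ancestor in $W$.
- On each component outside $P$, perform a run from the value at its parent. In addition, on passing from an entry to its exit, translate the rest of the run by $e_j$.

The additional translations affect only the first $d$ coordinates.

**Claim 10.1.** *The plan $\psi$ is $(3\varepsilon,R_1)$-diffuse. For each fixed set $U$ of core vertices and $r\in\{R_1,R_1+1\}$, with probability $1-o(1/n)$ we have*
$$M^r\psi_*U\le|U|/N+n^{-50}\ \text{ on }V,\qquad M^r\psi_*U\ge|U|/N-n^{-50}\ \text{ outside }Z_{\delta n}.$$

*Proof.* Apply Lemma 7.1 with $g=M^r(\cdot,z)$. There are at most $n^{305}$ runs, and $P$ contributes at most $n^{-100}$. By (7.1) and (7.2), $\bar S$ is at most the total weight divided by $N$, plus $n^{-80}$. This gives diffuseness and the upper bound.

For the lower bound, ignore $P$, the runs hanging from bridges, and the runs below stem vertices of index more than $\delta n/10$. Also ignore the first $(1-\beta)n$ generations of each run. By Lemma 8.1 and the choice of bridges, this ignores $O(N/n^{100})$ vertices.

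The remaining runs have deterministic starts of level at most $\delta n/10$. If $z\notin Z_{\delta n}$, Lemma 7.2 therefore applies throughout the support of $g$. For vertices of depth more than $3n$, it bounds their terms in $\bar S$ directly. For the other vertices it bounds the expectations of these terms. Their contributions from different runs are independent functions of the permutations, each at most $n^{-180}$. Lemma 4.1 completes the proof. ∎

**Step 4: Placing the gadgets.** For each gadget $g$, obtain $t_g$ by adding independent uniform letters to the value of $\psi$ at its entry. Use $R_1$ or $R_1+1$ letters, whichever gives the correct parity. The gadget makes the request $(\tau,j,t_g)$.

By Claim 10.1, the expected number $\lambda$ of requests $(\tau,j,x)$ is at most $2n_\tau/((d-2)N)+3n^{-50}$, with a matching lower bound outside $Z_{\delta n}$.

Fix $z$, and consider the fibres within distance $21$ of it. Each request lands in these with probability at most $n^{-100}$. Thus the probability that the numbers of requests there take prescribed values $k_i$ is at most
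$$\exp\Big(n^{-100}\sum_ik_i\Big)\prod_i\frac{e^{-\lambda_i}\lambda_i^{k_i}}{k_i!}.$$
This is at most twice the corresponding probability for independent Poisson variables with means $\lambda_i'=\lambda_i\exp(n^{-100})$.

Add independent *dummy* requests, with Poisson means $\theta_\tau/(d-2)-\lambda_i'\ge0$, and tile the fibres as in Section 9. By this comparison and (10.1), a.a.s. the conclusions of Lemma 9.2 hold at every $z$. Now delete the dummy tiles.

A fibre outside $Z_{\delta n}$ contains a dummy with probability at most $n^{-9}$. Hence, outside $Z_{1.2\delta n}$, this deletion changes each bounded statistic by a function $f$ such that
$$|f|\text{ is }o(1)\text{-sparse and }M^{20}|f|\le n^{-3}.\tag{10.2}$$
The same holds for the weighted counts of requests used below. Bounded changes on thin sets also satisfy (10.2). By (F1) and (F2), all such changes are $o(1)$-flat.

Call a gadget *failed* if it is unserved, if its tile meets $B^+$, or if a terminal of its tile lies in $B^*$.

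For each $x\in B$, also declare failed a separate gadget with $t_g$ within distance $21$ of $x$. We choose it to contain a vertex $v_x$ of degree at most two, of the parity of $x$, and at distance more than $2\ell_0^2$ from the terminals. At least half of each vertex class has degree at most two, so Lemma 9.2(1) gives at least $n^9$ candidates.

Remove the tiles of failed gadgets. The served gadgets affected have a thin set of positions.

**Step 5: Embedding the core and the failed gadgets.** Let $Y$ be the set of reservoir vertices outside $B^+\cup B^*$ and the tiles. The terminals of the remaining tiles are pinned where they lie.

For each failed gadget in turn, choose a letter $a$ such that $t_g+e_a$ and $t_g+e_j+e_a$ avoid $B$. Then choose a letter $a'$ taking both to unused vertices of $Y$. Pin its terminals there, and remove the pins from $Y$. By Lemmas 9.2(3) and 4.4, the pins a.a.s. remain $\varepsilon^+$-sparse, so there are always $\Omega(n)$ choices.

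The set $Y$ is rich outside $B\cup B^*$ for sets of size $2^{\ell_1}$, with a constant independent of $\varepsilon$. Lemma 6.1 embeds the core. By Claim 10.1 and (F2), the image of each of its vertex classes is $\varepsilon^+$-flat.

Next, place each $v_x$ at $x$, its parent at $x'$ and its child, if any, at $x''$. Cutting the failed gadgets at these vertices gives a pinned forest with $\ell=\ell_0$.

Let its plan equal $t_g$ at entries, $t_g+e_j$ at exits, and the pins at the other pinned vertices. It changes only on alternate edges among the $100$ just above each landing path. Apart from a thin family of gadgets, all probes of $g$ have position $t_g$ or $t_g+e_j$.

By Lemmas 9.1 and 9.2(1), applied to unserved requests weighted by their orders, this plan is $(O(\zeta_0),20)$-diffuse. The unused part of $Y$ is still $(s_0,c(\zeta))$-rich outside $B$, so Lemma 6.1 embeds the failed gadgets. By Lemma 9.2(1), (10.2) and (F2), the image of their non-terminal vertices in each class is $\zeta_0^+$-flat.

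**Step 6: The cap and the bulbs.** First complete the marks lying in $Z$. In Scheme I, embed each omitted vertex whose parent lies in $Z$, followed by its children. In Scheme II, perform two expansions for each long mark whose ear lies in $Z$.

In each case use unused vertices or dominoes of $Y$ one level lower. Hall's theorem applies, since there are at least $c(\zeta)n$ options each time, and each option can be reached from at most $3\delta n$ places.

Apply Lemma 8.2, with $Z'$ the set of unused vertices of $Z$. The rest of the bulbs forms a forest with at most $2^{0.991n}$ vertices. Its at most $2^{3\kappa_1n}$ roots are pinned in $Y_0\setminus B$.

Define a plan as follows, with $\rho=2^{-300}$. During the first $2\rho n$ generations, flip a random coordinate on every second edge. If the root vanishes on $C$, choose uniformly among the current zeros in $C$. Otherwise choose among the current ones in $C'$. Afterwards continue with runs, with $\beta=1/100$ and every $100$th edge idle.

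This process satisfies (7.1). Indeed, $a$ generations of the first phase reduce the largest point probability by a factor $O(2^{-100a})$, since each label must belong to a given set of at most $\rho n$ directions. Further, $h$ generations of a run give a factor $n^{O(1)}2^{-1.05h}$ until the distribution is nearly uniform. Finally, $\max\{100a,1.05h\}\ge1.01(a+h)$.

We bound $\bar S$ in Lemma 7.1 for an admissible weighting. By (7.1), probes of depth at least $2\rho n$ contribute $o(1)$.

A probe of depth $i<2\rho n$ is distributed as the result of $i'\ge i/2-2\ell_0-1$ random flips from its root. For each of the two kinds of root, one flip turns the $\zeta_0^+$-sparse measure of roots into a function bounded by $\zeta_0^+$. Each further flip multiplies its maximum by at most $40(\rho+3\delta)<1/100$. The total weight at depth $i$ is at most $4^i$ per root. Summing over $i$ gives $\bar S\le\zeta_0^+$.

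Thus the plan is $(\zeta_0^+,R_0)$-diffuse. It also a.a.s. avoids $Z_{(2\delta+\kappa)n}$. This holds by construction in the first phase, and by (7.1) and a union bound afterwards.

Lemma 6.1 embeds the rest of the bulbs in $Y$. By part (2) of that lemma, they do not meet $Z$ or the vertices used at the start of this step, so these need not be removed from $Y$.

**Step 7: The holes.** Call an unused vertex a *hole*. There are no holes in $Z\cup B$. Only omitted vertices (Scheme I) or expansions of long marks (Scheme II) remain to be embedded. Since $T$ is balanced, each parity class has as many holes as unembedded vertices.

In Scheme II, call a relay or free domino *intact* if it is unblocked and disjoint from $Z\cup B^+$. Let $X_\sigma$ be the set of holes of parity $\sigma$ outside intact dominoes.

**Claim 10.2.** *Each $X_\sigma$ is $\zeta^+$-sparse and $\zeta^+$-flat.*

*Proof.* Let $h$ indicate the vertices of parity $\sigma$ that, in the tiling of Step 4, are neither non-terminal vertices of tiles nor in unblocked relay or free dominoes. This statistic has mean $O(\zeta)$. So it is $\zeta^+$-sparse and $\zeta^+$-flat by Lemma 9.2, (F1) and (F2).

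We obtain $X_\sigma$ from $h$ by changes satisfying (10.2), by subtracting the flat images from Step 5, and by modifications inside $Z$ and on the set used in Step 6. The last modifications are small and $\zeta^+$-sparse. ∎

The same argument applies to the vertices outside $Z$ with a given role in the tiles, or in intact dominoes of a given colour. If their density is $O(\alpha)$, they form an $\alpha^+$-sparse, $\alpha^+$-flat set. Also, outside $Z_{1.5\delta n}$, the token, ear or socket dominoes not used by tiles form a $\zeta^+$-sparse set.

**Step 8: Absorption in Scheme I.** Let $\mu$ count the holes of class 1, and let $\nu$ count the parents of the remaining omitted vertices of kind 1. Then $\mu-\nu$ is $\zeta^+$-flat and has sum zero. Apply Lemmas 5.2 and 5.3 with $\Omega=V\setminus Z$ and with $\mathcal D$ the occupied token 1 dominoes in $\Omega$.

Along each resulting augmenting path, move the child of $x_i'$ from $x_i$ to $x_{i-1}$ for $1\le i\le j$. Then place the omitted child of $x'_{j+1}$ at $x_j$. This fills class 1.

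Remove the children of the vertices that were moved. All unembedded vertices are now leaves in class 2. Let $\mu$ count the holes, and let $\nu$ count the parents of these leaves with multiplicity. Both measures are $\gamma_1^+$-sparse.

Their difference is $\gamma_1^+$-flat. Indeed, each new hole is joined to the new position of its former parent by a path of length three through a token 1 domino. Each newly embedded vertex of kind 1 is adjacent to its own parent. These paths have $\gamma_1^+$-sparse throughput, and after subtracting them only the flat measures of Step 7 remain.

Apply Lemmas 5.2 and 5.3 again, with $\Omega=V\setminus Z_{1.5\delta n}$ and the occupied token 2 dominoes. Moving the leaves along the resulting paths completes the embedding.

**Step 9: Absorption in Scheme II.** The sets $X_0$ and $X_1$ have equal size. Apply Lemmas 5.2 and 5.3 to them, with $\Omega=V\setminus Z$ and $\mathcal D$ the intact relay dominoes. This gives a perfect matching $\mathcal M$ in $G_1$ on $X_0\cup X_1\cup\bigcup\mathcal D$, which is a $\gamma_1^+$-sparse set. Edges of $\mathcal M$ in direction $1$ will count as free dominoes.

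For each other edge $xx'\in\mathcal M$, at least $c(\gamma_2)n$ directions $a$ have the following properties:

- $x+e_a$ lies in the ear of an incomplete long mark;
- $x'+e_a$ lies in an intact free domino;
- $G_1$ contains the path
$$x+e_a,\ \ x,\ \ x',\ \ x'+e_a,\ \ x'+e_a+e_1,\ \ x+e_a+e_1.$$

Each domino occurs in at most $\gamma_1^+n$ of these options. The rainbow matching lemma of [9, Section 5.1] states that a multigraph with at least $k\ge10$ edges of each colour and maximum degree at most $k/12$ has a matching with one edge of each colour. Hence we can choose disjoint options for all these edges of $\mathcal M$. Replace each chosen ear by its path. This inserts four vertices and completes that mark.

All holes now lie in free dominoes. Each incomplete long mark has consecutive coloured dominoes $s_1,\dots,s_4$ of alternating parity. We shall expand one of $s_1,s_2$ and one of $s_3,s_4$.

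Let $\mu$ count the remaining free dominoes, and let $\nu$ count the dominoes $s_1,s_3$ of incomplete marks. Place the mass of each domino at its even vertex. These measures have equal mass and are $\gamma_2^+$-sparse.

Their difference is $\gamma_2^+$-flat. By Step 7, this was true before $\mathcal M$ was processed. Each edge of $\mathcal M$ then changed it by a unit mass at its even end, up to a flow along short paths inside $V(\mathcal M)$ and the ear, hook and free dominoes. These paths use each vertex $O(1)$ times. The set of even ends of $\mathcal M$ is itself flat, by Step 7.

Lemma 5.2 gives a flow from $\mu$ to $\nu$ in $\Omega=V\setminus Z_{1.5\delta n}$. Decompose it into weighted paths, and group these by the parity $\sigma$ of their first domino. Where necessary, extend a path from $s_1$ to $s_2$, or from $s_3$ to $s_4$, so that its last domino has the opposite parity.

For each $\sigma$, apply Lemma 5.3 with $\mathcal D$ the occupied socket–filler cells in $\Omega$ whose filler has parity $\sigma$. The two sets $\mathcal D$ are disjoint. We therefore have a fractional flow through cells of capacity one, which sends one unit from each free domino and one unit into each pair $\{s_1,s_2\}$ or $\{s_3,s_4\}$.

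Take an integral flow with the same properties, and change the expansions along its paths. Every socket is still expanded exactly once, every incomplete long mark is expanded twice, and every hole is used. This embeds $T$ in $G\cup H$. ∎

### 10.2. Proofs of Theorems 1.1 and 1.3 and Corollary 1.2

Couple the $\mathcal Q^n$-process and the graphs $\mathcal Q^n_p$ by giving the edges independent uniform weights. For fixed $p<1/2$, a.a.s. $\mathcal Q^n_p$ has an isolated vertex [7]. Hence the first graph $H$ of minimum degree two a.a.s. contains $\mathcal Q^n_{1/2-\varepsilon_0}$. By Theorem 1.4(2), $H$ is universal, which proves Theorem 1.3.

For fixed $p>1/2$, a union bound shows that a.a.s. $\delta(\mathcal Q^n_p)\ge2$. Theorem 1.1 follows.

Taking $p=1$ gives Havel's conjecture for large $n$. Finally, extend any binary tree of order at most $2^n$ to one of order exactly $2^n$, and join two copies of it by an edge between corresponding leaves. The result is balanced and binary, so it embeds in $\mathcal Q^{n+1}$. ∎

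## References

1. N. Alon, M. Krivelevich and B. Sudakov, Embedding nearly-spanning bounded degree trees, *Combinatorica* 27 (2007), 629–644.
2. M. Anastos, Linear-length cycles in the supercritical percolated hypercube, arXiv:2611.05634.
3. M. Anastos, S. Diskin, J. Erde, M. Kang, M. Krivelevich and L. Lichev, Nearly spanning cycle in the percolated hypercube, arXiv:2505.04436.
4. S. Bhatt and J.-Y. Cai, Take a walk, grow a tree, *Proc. 29th FOCS* (1988), 469–478.
5. S. N. Bhatt, F. R. K. Chung, F. T. Leighton and A. L. Rosenberg, Efficient embeddings of trees in hypercubes, *SIAM J. Comput.* 21 (1992), 151–162.
6. S. N. Bhatt and I. C. F. Ipsen, *How to embed trees in hypercubes*, research report, Yale University (1985).
7. B. Bollobás, Complete matchings in random subgraphs of the cube, *Random Structures Algorithms* 1 (1990), 95–104.
8. J. D. Burtin, The probability of connectedness of a random subgraph of an $n$-dimensional cube, *Problemy Peredači Informacii* 13 (1977), 90–95.
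9. P. Condon, A. Espuny Díaz, A. Girão, D. Kühn and D. Osthus, Hamiltonicity of random subgraphs of the hypercube, arXiv:2007.02891.
10. D. A. Freedman, On tail probabilities for martingales, *Ann. Probab.* 3 (1975), 100–118.
11. J. Friedman and N. Pippenger, Expanding graphs contain all small trees, *Combinatorica* 7 (1987), 71–76.
12. L. H. Harper, Optimal assignments of numbers to vertices, *J. Soc. Indust. Appl. Math.* 12 (1964), 131–135.
13. I. Havel, On Hamiltonian circuits and spanning trees of hypercubes, *Časopis Pěst. Mat.* 109 (1984), 135–152.
14. I. Havel and P. Liebl, One-legged caterpillars span hypercubes, *J. Graph Theory* 10 (1986), 69–77.
15. K. Kabyl, A. Berrachedi and É. Sopena, A note on the cubical dimension of new classes of binary trees, *Czechoslovak Math. J.* 65 (2015), 151–160.
16. J. Kahn, A linear programming perspective on the Frankl–Rödl–Pippenger theorem, *Random Structures Algorithms* 8 (1996), 149–157.
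17. M. Krivelevich, Embedding spanning trees in random graphs, *SIAM J. Discrete Math.* 24 (2010), 1495–1500.
18. F. T. Leighton, M. J. Newman, A. G. Ranade and E. J. Schwabe, Dynamic tree embeddings in butterflies and hypercubes, *SIAM J. Comput.* 21 (1992), 639–654.
19. R. Montgomery, Spanning trees in random graphs, *Adv. Math.* 356 (2019), 106793.
20. L. Nebeský, On cubes and dichotomic trees, *Časopis Pěst. Mat.* 99 (1974), 164–167.
21. A. Wagner, Embedding arbitrary binary trees in a hypercube, *J. Parallel Distrib. Comput.* 7 (1989), 503–520.
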